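\documentclass[reqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{On analyticity of nonradiative solutions and large time smoothing for the three dimensional nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $H^1$-bounded solutions of the focusing cubic and the cubic-quintic Schr\"odinger equations in $\R^3$, with no assumption of symmetry, smallness or spatial decay. We prove that a solution with no radiation as $t\to\pm\infty$ is real analytic in space and time, with a radius that depends only on its $H^1$ bound. It follows that every bounded solution, however rough, becomes analytic as $t\to\infty$, up to an error that tends to zero in $L^2\cap L^6$ and in uniformly local $H^1$. Asymptotic smoothness of finite order was proved for radial solutions of the cubic equation by Tao (Dyn. Partial Differ. Equ. 1 (2004)), who left the nonradial case open.
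\end{abstract}

\section{Introduction and main results}

This paper concerns the regularity of the part of a nonlinear Schr\"odinger wave that does not disperse. We consider
\begin{equation}\label{nls}
i\p_tu+\Delta u=F(u),\qquad F(u)=-|u|^2u+\mu|u|^4u,\qquad \mu\in\{0,1\},
\end{equation}
where $u(t,x)$ is complex valued, $x\in\R^3$, and $u(0)\in H^1(\R^3)$. For $\mu=0$ this is the focusing cubic equation. For $\mu=1$ it is the cubic-quintic equation, which is energy critical. Both are basic models in nonlinear optics and in the theory of Bose gases, and both have solitons \cite{caz,kopv}.

The soliton resolution conjecture predicts that a generic bounded solution splits, as $t\to\infty$, into a free wave and finitely many solitons; see \cite{soffer,tao07}, and \cite{hjw} for a recent weak form. A soliton profile solves an elliptic equation and is therefore analytic. So the conjecture contains a smoothing effect for a time reversible equation: whatever remains after the radiation has left should be very regular, even if the data are only in $H^1$.

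Tao \cite{tao04} proved a result of this kind for radial solutions with $\mu=0$. Up to a free wave and an error tending to zero in $\dot H^1$, such a solution has any prescribed finite number of bounded derivatives. His proof relies on the decay of radial functions and on a splitting into incoming and outgoing waves. At the end of the introduction of \cite{tao04} he raised the question of asymptotic smoothness and localization without symmetry. In \cite{tao07} he constructed an attractor for nonradial solutions in dimensions $d\geq5$, by a double Duhamel argument whose time integral diverges when $d=3$. Smoothness is also known for special nondispersive solutions, such as the multi-solitons studied in \cite{cf}, and for nondispersive solutions of generalized KdV equations \cite{lm,fr}. The analyticity results for Schr\"odinger equations that we are aware of need a source of analyticity: analytic data \cite{tes}, exponentially decaying data \cite{hs,chi}, damping \cite{ot}, or a region where the solution is already analytic \cite{ll}. Here we show that the absence of radiation is enough, and we answer the smoothness part of Tao's question in uniformly local norms.

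We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and $\p^\alpha$, $\alpha\in\mathbb N_0^4$, for derivatives in $(t,x)$. A solution is a function in $C_tH^1\cap L^2_{t,loc}W^{1,6}$ that satisfies Duhamel's formula. For $E>0$, let $\Sol_E^+$ and $\Sol_E$ be the sets of solutions on $[0,\infty)$ and on $\R$, respectively, with $\sup_t\|u(t)\|_{H^1}\leq E$. We need the following facts from the Cauchy theory.

\begin{lemma}[\cite{caz} for $\mu=0$, Theorem 1.1 in \cite{tvz} for $\mu=1$]\label{cauchy}
If $u\in\Sol_E^+$ and $J\subset[0,\infty)$ is an interval of length one, then
\begin{equation}\label{str}
\|u\|_{L^2(J;W^{1,6})}\leq C(E).
\end{equation}
If $\mu=1$, every $u(0)\in H^1$ generates a unique global solution. By conservation of mass and energy, this solution lies in $\Sol_E$ for some $E$.
\end{lemma}

For $u\in\Sol_E^+$ the norm $\|F(u(t))\|_1$ is bounded. By the dispersive estimate, $e^{-it\Delta}u(t)$ therefore has a weak limit $u_+$ in $H^1$ as $t\to+\infty$; see \eqref{duh} below. We call $u_+$ the \emph{radiation state}. For $u\in\Sol_E$ we define $u_-$ in the same way as $t\to-\infty$, and we say that $u$ is \emph{nonradiative} if $u_+=u_-=0$.

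\begin{theorem}[Analyticity]\label{t1}
Let $E>0$.
\begin{enumerate}[(1)]
\item If $u\in\Sol_E^+$ and $u_+=0$, then $u$ is smooth, and
\begin{equation}\label{smooth}
\sup_{t\geq0}\|\p^\alpha u(t)\|_p\leq C(\alpha,p,E)\qquad\text{for all }\alpha\in\mathbb N_0^4,\ 2<p\leq\infty.
\end{equation}
\item There are constants $C$ and $\Lambda$, depending only on $E$, such that every nonradiative $u\in\Sol_E$ satisfies
\begin{equation}\label{analytic}
\sup_{t\in\R}\big(\|\p^\alpha u(t)\|_3+\|\p^\alpha u(t)\|_\infty\big)\leq C\Lambda^{|\alpha|}\,|\alpha|!\qquad\text{for all }\alpha\in\mathbb N_0^4.
\end{equation}
In particular, $u$ extends to a bounded holomorphic function on $\{(t,x)\in\C^4:|\mathrm{Im}\,t|+|\mathrm{Im}\,x|<\sigma\}$, where $\sigma=\sigma(E)>0$.
\end{enumerate}
\end{theorem}

Part (1) applies to every solution that approaches a sum of solitons in $H^1$, whatever their profiles, their speeds and the rate of convergence. Part (2) has the following consequences.

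\begin{corollary}\label{cor}
\begin{enumerate}[(1)]
\item Let $u\in\Sol_E$. Suppose that each $u(t)$ is a sum of a bounded number of translates of elements of a fixed compact subset of $L^2$. Then \eqref{analytic} holds. In particular, all time periodic, quasi-periodic and almost periodic $H^1$ solutions are analytic in $(t,x)$.
\item Two nonradiative solutions that agree on a subset of $\R^{1+3}$ of positive measure are equal.
\end{enumerate}
\end{corollary}

We now turn to arbitrary bounded solutions. For $\mu=1$, the first two parts of the next theorem hold for all initial data in $H^1$.

\begin{theorem}[Large time smoothing]\label{t2}
For each $E>0$ there are $C,\sigma>0$ such that every $u\in\Sol_E^+$ has the following properties.
\begin{enumerate}[(1)]
\item Let $t_n\to\infty$ and $x_n\in\R^3$. Along a subsequence, $u(t_n+\cdot,x_n+\cdot)$ converges in $C([-R,R];H^1(B_R))$, for every $R$, to a nonradiative solution in $\Sol_E$. The limit therefore satisfies \eqref{analytic}.
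\item One can write $u(t)=a(t)+r(t)$, where $\|a(t)\|_{H^1}\leq E$, the function $a(t)$ extends holomorphically to $\{|\mathrm{Im}\,x|<\sigma\}$ with modulus at most $C$, and
\[
\lim_{t\to\infty}\Big(\|r(t)\|_2+\|r(t)\|_6+\sup_{y\in\R^3}\|r(t)\|_{H^1(B_1(y))}\Big)=0.
\]
\item If $\mu=0$ and $u$ is radial, there are functions $b(t)$ with $\|e^{\sigma|\nabla|}b(t)\|_2\leq C$ and
\[
\lim_{t\to\infty}\|u(t)-e^{it\Delta}u_+-b(t)\|_{H^1}=0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Analyticity in time does not follow from analyticity in space. For the free wave with Fourier datum $e^{-|\xi|}$, the $k$th time derivative at the origin has size $(2k+2)!$.

Also, ``analytic'' cannot be replaced by ``entire'' in Theorem \ref{t1}. Let $\mu=0$ and let $Q$ be the radial ground state of $\Delta Q=Q-Q^3$. If $Q$ were entire, then $q(\rho)=Q(i\rho,0,0)$ would be a global solution of $q''+\frac2\rho q'=q^3-q$ with $q(0)>1$ and $q'(0)=0$. This contradicts the Keller--Osserman theorem.
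\end{remark}

\begin{remark}
For nonradial solutions we do not prove that the error in Theorem \ref{t2} tends to zero in the global $H^1$ norm. Nor do we obtain the spatial localization that is also discussed in \cite{tao04}.
\end{remark}

The proof is a Gevrey type estimate in the spirit of \cite{ft}, in which the escape of fast waves takes the place of dissipation. We split the frequencies at a fixed radius and show that the linearized Duhamel operator is a contraction on the high ones. Such contractions were used to prove analyticity in \cite{hr,ll}, and the use of the bilinear Strichartz estimate for asymptotic regularity comes from \cite{tao07}.

The contraction holds in $L^2+L^\infty$, and this gives smoothness. It does not give analyticity, because a product of three high order derivatives must be placed in $L^1$, and interpolation with the mass destroys the factorial bounds. To overcome this we use the double Duhamel idea of \cite{ckstt,tao07} in a truncated form. The resulting integral is finite in three dimensions and yields a weak $L^3$ bound. That bound misses $L^3$ only by a logarithm, which costs a power of the order of differentiation, and the factorial weights absorb this power.

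Theorem \ref{t1} and Corollary \ref{cor} are proved in Section 2, and Theorem \ref{t2} in Section 3.

\section{Proof of Theorem \ref{t1} and Corollary \ref{cor}}

Implicit constants may depend on $E$, but not on the solution or on the order of differentiation. The letters $M,N$ denote dyadic numbers $\geq1$. The multiplier $P_{\leq N}$ has symbol $\chi(\xi/N)$, where $0\leq\chi\leq1$ is smooth and radial, $\chi=1$ for $|\xi|\leq1$ and $\chi=0$ for $|\xi|\geq2$. We set $P_{>N}=1-P_{\leq N}$, $P_1=P_{\leq1}$, and $P_N=P_{\leq N}-P_{\leq N/2}$ for $N\geq2$. We abbreviate $u_{\leq N}=P_{\leq N}u$ and $u_{>N}=P_{>N}u$.

Let $W=L^1\cap L^2$, with norm $\max(\|\cdot\|_1,\|\cdot\|_2)$, and let $X=L^2+L^\infty$ be its dual. Then $\|fg\|_1\leq\|f\|_X\|g\|_W$, and $\|P_Nf\|_\infty\lesssim N^{3/2}\|P_Nf\|_X$. The dispersive estimate $\|e^{it\Delta}f\|_\infty\lesssim|t|^{-3/2}\|f\|_1$ and the density of $W$ in $L^2$ give
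\begin{equation}\label{decay}
\lim_{|t|\to\infty}\|e^{it\Delta}f\|_X=0\qquad\text{for all }f\in L^2.
\end{equation}
Besides the Strichartz estimates \cite{kt}, we use the bilinear estimate \cite{bour,kv}
\begin{equation}\label{bil}
\big\|(e^{it\Delta}P_{\leq M}f)(e^{it\Delta}P_{>N}g)\big\|_{L^2(\R^{1+3})}\lesssim MN^{-1/2}\|f\|_2\|g\|_2,\qquad N\geq8M.
\end{equation}

Suppose that the norms of $G$ in $L^1(J;L^1)$ are bounded uniformly over unit intervals $J$. We define the distributions $\I_\pm G(t)$ by
\[
\la\I_\pm G(t),\phi\ra=i\int_0^{\pm\infty}\la G(t+s),e^{is\Delta}\phi\ra\,ds
\]
for Schwartz functions $\phi$, where $\la f,g\ra=\int f\bar g\,dx$. Splitting the integral at $|s|=1$ shows that
\begin{equation}\label{basic}
\|\I_\pm G(t)\|_X\lesssim\sup_s\|G(s)\|_W .
\end{equation}
For $u\in\Sol_E^+$ we have $\|F(u)\|_1\leq\|u\|_3^3+\|u\|_5^5\lesssim1$. We may therefore send the initial time to $+\infty$ in Duhamel's formula. This proves that $u_+$ exists and that
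\begin{equation}\label{duh}
u(t)=e^{it\Delta}u_++\I_+F(u)(t).
\end{equation}
For $u\in\Sol_E$ the same formula holds with $u_-$ and $\I_-$. Finally we set $V(f)=|f|^2+\mu|f|^4$.

\subsection{The high frequency estimate}

\begin{proposition}\label{gain}
For every $\e>0$ there are $\delta>0$ and $N_0$, depending only on $\e$ and $E$, with the following property. Let $u\in\Sol_E^+$ satisfy
\begin{equation}\label{smallrad}
\sup_{s\geq0}\|\nabla e^{is\Delta}u_+\|_X\leq\delta,
\end{equation}
and let $\nu$ be a probability measure on $\R^3$. If $|G|\leq(\nu*V(u))\,|w|$ on $[0,\infty)\times\R^3$, then
\[
\|P_{>N}\I_+G(t)\|_X\leq\e\sup_{s\geq0}\|w(s)\|_X\qquad\text{for all }t\geq0,\ N\geq N_0.
\]
\end{proposition}

The quintic term is energy critical, so we must first exclude concentration at small scales. We do this in the next lemma, whose proof is given after that of the proposition.

\begin{lemma}\label{noconc}
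Let $\mu=1$. For every $\eta>0$ there are $\delta>0$ and $M_0$, depending only on $\eta$ and $E$, such that every $u\in\Sol_E^+$ with $\|\nabla u_+\|_X\leq\delta$ satisfies
\[
\|P_Nu(0)\|_\infty\leq\eta N^{1/2}\qquad\text{for all }N>M_0.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{gain}]
Let $\phi$ be a Schwartz function with $\|\phi\|_W\leq1$, and put $\psi(s)=e^{i(s-t)\Delta}P_{>N}\phi$. By duality, Minkowski's inequality and translation invariance, it suffices to prove that
\begin{equation}\label{goal}
\int_t^\infty\|V(u(s))\psi(s)\|_W\,ds\leq\e .
\end{equation}
Below, $J\subset[0,\infty)$ is a unit interval, and space-time norms are taken on $J\times\R^3$.

Since $\|u\|_8^4\leq\|u\|_6^3\|u\|_\infty\lesssim\|u\|_{W^{1,6}}$, the bound \eqref{str} gives $\|V(u)\|_{L^1W}\lesssim1$. Moreover $\|\psi(s)\|_\infty\lesssim|s-t|^{-3/2}$. So for every integer $T\geq1$, the range $s\geq t+T$ contributes at most $CT^{-1/2}$ to \eqref{goal}.

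On each of the remaining $T$ unit intervals we use $V(u)\lesssim V(u_{\leq M})+V(u_{>M})$, where $M\leq N/8$.

For the first term, note that $\|P_{\leq M}F(u)\|_2\lesssim M^{3/2}$. Duhamel's formula on $J$, Minkowski's inequality and \eqref{bil} give $\|u_{\leq M}\psi\|_{L^2L^2}\lesssim M^{5/2}N^{-1/2}$. The function $|u_{\leq M}|+|u_{\leq M}|^3$ has norm $O(M^{3/2})$ in $L^2\cap L^\infty$. Hence
\[
\|V(u_{\leq M})\psi\|_{L^1W}\lesssim M^4N^{-1/2}.
\]

For the second term, write $h=u_{>M}$. H\"older's inequality gives
\begin{align*}
\|h^2\psi\|_1&\leq\|h\|_2\|h\|_3\|\psi\|_6, &\|h^2\psi\|_2&\leq\|h\|_6^2\|\psi\|_6,\\
\|h^4\psi\|_1&\leq\|h\|_3\|h\|_6^3\|\psi\|_6, &\|h^4\psi\|_2&\leq\|h\|_{12}^4\|\psi\|_6.
\end{align*}
We have $\|\psi\|_{L^2L^6}+\|h\|_{L^\infty H^1}\lesssim1$ and $\|h\|_{L^\infty L^3}\lesssim M^{-1/2}$. By \eqref{str} we also have $\|h\|_{L^2L^6}\lesssim M^{-1}$. Therefore
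\[
\|V(h)\psi\|_{L^1W}\lesssim M^{-1/2}+\mu\|h\|_{L^8L^{12}}^4.
\]

Let $\mu=1$. Given $\eta>0$, take $\delta$ and $M_0$ from Lemma \ref{noconc}, and let $M\geq M_0$. The time translate $u(s+\cdot)$ has radiation state $e^{is\Delta}u_+$, so by \eqref{smallrad} the lemma applies at every time $s\geq0$. For dyadic $L>M$ we obtain
\[
|P_Lu|\lesssim\min\big(\eta L^{1/2},\,L^{-1}\mathcal M|\nabla u|\big),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Summing in $L$, as in \cite{hed}, gives $|h|\lesssim\eta^{2/3}(\mathcal M|\nabla u|)^{1/3}$. Hence
\[
\|h\|_{L^8L^{12}}\lesssim\eta^{2/3}\|\nabla u\|_{L^{8/3}L^4}^{1/3}\lesssim\eta^{2/3},
\]
where the last step interpolates between $L^\infty L^2$ and $L^2L^6$.

Altogether, the left side of \eqref{goal} is at most
\[
CT^{-1/2}+CT\big(\mu\eta^{8/3}+M^{-1/2}+M^4N^{-1/2}\big).
\]
We choose $T$, then $\eta$, then $M$, and finally $N_0$.
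\end{proof}

\begin{proof}[Proof of Lemma \ref{noconc}]
Suppose that the lemma fails. After space translations, there are $u_n\in\Sol_E^+$ and $N_n\to\infty$ such that $\|\nabla(u_n)_+\|_X\to0$ and
\begin{equation}\label{conc}
N_n^{-1/2}|P_{N_n}u_n(0,0)|\geq\eta.
\end{equation}
Set $U_n(s,y)=N_n^{-1/2}u_n(N_n^{-2}s,N_n^{-1}y)$. Then
\[
i\p_sU_n+\Delta U_n=G_n:=|U_n|^4U_n-N_n^{-1}|U_n|^2U_n,\qquad\|G_n(s)\|_1\lesssim N_n^{1/2}.
\]
The sequence $U_n$ is bounded in $L^\infty([0,\infty);\dot H^1)$. By \eqref{str}, $\nabla U_n$ is bounded in $L^2([0,N_n^2];L^6)$. By the equation, $\p_sU_n$ is bounded in $L^\infty H^{-1}_{loc}$. So a subsequence converges in $L^5_{loc}(\R^3)$, locally uniformly in $s\geq0$. The limit $U$ solves $i\p_sU+\Delta U=|U|^4U$, with $U\in L^\infty\dot H^1$ and $\nabla U\in L^2([0,\infty);L^6)$.

Let $\hat\phi\in C_c^\infty(\R^3\setminus\{0\})$, and write $\phi=\operatorname{div}\Phi$ with $\Phi$ Schwartz. In this paragraph constants may depend on $\phi$. Rescaling \eqref{duh} gives
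\[
\la U_n(0),\phi\ra=N_n^{5/2}\la(u_n)_+,\phi(N_n\cdot)\ra+i\int_0^\infty\la G_n(s),e^{is\Delta}\phi\ra\,ds.
\]
The first term is at most $N_n^{3/2}\|\nabla(u_n)_+\|_X\|\Phi(N_n\cdot)\|_W$, which tends to zero. By the dispersive estimate, the integral over $s\geq N_n^2$ is $O(N_n^{-1/2})$. For $s\leq N_n^2$ we integrate by parts in $y$ and use
\begin{gather*}
\|e^{is\Delta}\Phi\|_6\lesssim(1+s)^{-1},\\
\|\nabla(|U_n|^2U_n)\|_{6/5}\lesssim1,\qquad\|\nabla(|U_n|^4U_n)\|_{6/5}\lesssim\|\nabla U_n\|_6 .
\end{gather*}
Thus the cubic term contributes $O(N_n^{-1}\log N_n)$. For $A\geq1$, the quintic term on $[A,N_n^2]$ contributes $O(A^{-1/2})$. On $[0,A]$ we pass to the limit, since $|U_n|^4U_n$ is bounded in $L^{6/5}$ and converges in $L^1_{loc}$. Letting $n\to\infty$ and then $A\to\infty$, we find that $U(0)=i\int_0^\infty e^{-is\Delta}(|U|^4U)(s)\,ds$.

Duhamel's formula now gives
\[
U(s)=i\int_s^\infty e^{i(s-s')\Delta}(|U|^4U)(s')\,ds'\qquad\text{for all }s\geq0 .
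\]
By the endpoint Strichartz estimate, $U\in C([0,\infty);\dot H^1)$, and on every interval $[s,\infty)$ we have
\begin{equation}\label{small}
\|\nabla U\|_{L^\infty L^2}+\|\nabla U\|_{L^2L^6}\leq C\|\nabla U\|_{L^\infty L^2}^4\|\nabla U\|_{L^2L^6}.
\end{equation}
So $U$ vanishes on any such interval on which $\|\nabla U\|_{L^\infty L^2}$ is small. This is the case for large $s$, because the right side of \eqref{small} tends to zero as $s\to\infty$. By continuity in $\dot H^1$, the set of $s\geq0$ such that $U=0$ on $[s,\infty)$ is then nonempty, open and closed. Hence $U(0)=0$, and $U_n(0)\rightharpoonup0$ in $\dot H^1$. The left side of \eqref{conc} is the modulus of the pairing of $U_n(0)$ with a fixed Schwartz function, so we have a contradiction.
\end{proof}

\subsection{Smoothness of solutions without future radiation}

We prove part (1) of Theorem \ref{t1}. Let $u_+=0$, and set $\gamma_N=\sup_{t\geq0}\|u_{>N}(t)\|_X$, so that $\gamma_N\leq E$. For $N\geq16$, the Fourier transform of $F(u_{\leq N/16})$ is supported in $|\xi|\leq 10N/16$. Hence \eqref{duh} gives
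\[
u_{>N}=P_{>N}\I_+G,\qquad G=F(u)-F(u_{\leq N/16}).
\]
Let $\kappa$ be the convolution kernel of $P_{\leq N/16}$, and put $\nu=\frac12(\delta_0+|\kappa|\,dx/\|\kappa\|_1)$. By Jensen's inequality,
\[
|G|\lesssim\big(V(u)+V(u_{\leq N/16})\big)|u_{>N/16}|\lesssim(\nu*V(u))\,|u_{>N/16}|.
\]
Fix $k$. Proposition \ref{gain} gives $\gamma_N\leq16^{-k}\gamma_{N/16}$ for all $N\geq N_0(k,E)$. By iteration, $\gamma_N\leq C(k,E)N^{-k}$.

Consequently $\|P_Nu(t)\|_\infty$ decays faster than any power of $N$, uniformly in $t$. Since $\|P_Nu\|_2\leq E$, so does $\|P_Nu(t)\|_p$ for each $p>2$. This proves \eqref{smooth} for space derivatives. By interpolation, these derivatives are continuous in time. By \eqref{nls}, every $\p^\alpha u$ is a polynomial, without constant term, in $u$, $\bar u$ and their space derivatives. Thus \eqref{smooth} holds for all $\alpha$. \qed

\subsection{A weak $L^3$ estimate for nonradiative sources}

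Let $f^*$ be the decreasing rearrangement of $|f|$. We use the two translation invariant norms
\[
\|f\|_Y=\sup_{1\leq|\Omega|<\infty}|\Omega|^{-1/6}\|f\|_{L^2(\Omega)},\qquad\|f\|_Z=\|f\|_\infty+\int_0^\infty f^*(s)s^{-2/3}\,ds,
\]
where $\Omega$ runs over measurable subsets of $\R^3$. The definitions give
\begin{equation}\label{rearr}
\begin{gathered}
\int_0^1f^*(s)^2ds\leq\|f\|_Y^2,\qquad f^*(s)\leq s^{-1/3}\|f\|_Y\quad(s\geq1),\\
f^*(s)\leq s^{-1/3}\|f\|_Z\quad(s>0).
\end{gathered}
\end{equation}
Together with H\"older's inequality, these imply $\|f\|_X\lesssim\|f\|_Y\leq\|f\|_3\leq\|f\|_Z$.

The next lemma is the only place where both time directions are used.

\begin{lemma}\label{weak}
Let $G:\R\to W$ be measurable and bounded. If $\I_+G(t)=\I_-G(t)$ for all $t$, then
\[
\sup_t\|\I_+G(t)\|_Y\lesssim\sup_t\|G(t)\|_W.
\]
\end{lemma}

\begin{proof}
We may assume that $\sup_t\|G(t)\|_W=1$, and it suffices to estimate $\I_+G(0)$. By \eqref{basic}, the identity $\I_+G(s')=\I_-G(s')$ can be tested against $G(s')\in W$. This gives
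\[
\int_\R\la e^{-is\Delta}G(s),e^{-is'\Delta}G(s')\ra\,ds=0\qquad\text{for every }s'.
\]
The integrand is $O(\min(1,|s-s'|^{-3/2}))$. Let $A_T=i\int_0^Te^{-is\Delta}G(s)\,ds$. Integrating the last identity over $s'\in[0,T]$, we obtain
\begin{align*}
\|A_T\|_2^2&=-\int_0^T\!\!\int_{\R\setminus[0,T]}\la e^{-is\Delta}G(s),e^{-is'\Delta}G(s')\ra\,ds\,ds'\\
&\lesssim\int_0^T\big((s')^{-1/2}+(T-s')^{-1/2}\big)ds'\lesssim T^{1/2}.
\end{align*}
On the other hand, $\|\I_+G(0)-A_T\|_\infty\lesssim T^{-1/2}$ by the dispersive estimate. Hence
\[
\|\I_+G(0)\|_{L^2(\Omega)}\lesssim T^{1/4}+T^{-1/2}|\Omega|^{1/2}.
\]
The choice $T=|\Omega|^{2/3}$ finishes the proof.
\end{proof}

\begin{lemma}\label{lorentz}
The following hold with absolute constants.
\begin{enumerate}[(1)]
\item $\|fgh\|_W\lesssim\|f\|_Y\|g\|_Z\|h\|_Z$.
\item If $\|g\|_Y+\|g\|_\infty\leq m$ and $\|g\|_2\leq Lm$ with $L\geq1$, then $\|g\|_Z\lesssim m(1+\log L)$.
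\end{enumerate}
\end{lemma}

\begin{proof}
For (1), normalize the three norms to be one. For $q=1,2$, the Hardy--Littlewood rearrangement inequality gives $\|fgh\|_q^q\leq\int_0^\infty(f^*g^*h^*)^q\,ds$. By \eqref{rearr}, the integral over $(0,1)$ is at most one. For $s\geq1$ we have $f^*g^*h^*\leq s^{-2/3}g^*\leq1$. So the integral over $(1,\infty)$ is also at most one.

For (2), split the integral in the definition of $\|g\|_Z$ at $s=1$ and $s=L^6$. The first part is at most $3m$. The second is at most $6m\log L$ by \eqref{rearr}. The third is at most $\sqrt3L^{-1}\|g\|_2\leq\sqrt3m$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Analyticity in space and time}

We prove part (2) of Theorem \ref{t1}. Let $u\in\Sol_E$ be nonradiative, and write $F=F(u)$. Part (1) applies to all time translates of $u$, so \eqref{smooth} holds on all of $\R$. Each $\p^\alpha F$ is a sum of products of three or five derivatives of $u$ and $\bar u$, and is therefore bounded in $W$. Set
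\[
a_k=\max_{|\alpha|=k}\sup_t\big(\|\p^\alpha u(t)\|_Y+\|\p^\alpha F(t)\|_W\big),\qquad z_k=\max_{|\alpha|=k}\sup_t\|\p^\alpha u(t)\|_Z.
\]
Then $a_k\leq C(k,E)<\infty$. Differentiating \eqref{duh} and its analogue for $t\to-\infty$ under the integral sign, we get
\begin{equation}\label{both}
\p^\alpha u=\I_+\p^\alpha F=\I_-\p^\alpha F .
\end{equation}

\medskip\noindent\emph{Step 1. The top order estimate.}
Let $|\alpha|=k\geq1$ and $w=\p^\alpha u$. Write
\[
\p^\alpha F=F'(u)w+R_\alpha,
\]
where $F'$ is the real differential of $F$, so that $|F'(u)w|\leq5V(u)|w|$. Put $r_k=\max_{|\alpha|=k}\sup_t\|R_\alpha(t)\|_W$. We claim that
\begin{equation}\label{top}
a_k\lesssim a_{k-1}+r_k.
\end{equation}

Fix $N=N_0$ from Proposition \ref{gain} with $\e=1/10$. This number depends only on $E$. By \eqref{both} and \eqref{basic},
\[
\sup_t\|P_{>N}w\|_X\leq\tfrac12\sup_t\|w\|_X+Cr_k.
\]
If $\alpha$ contains a space derivative, then $\|P_{\leq N}w\|_X\lesssim Na_{k-1}$. Otherwise $w=i\Delta\p_t^{k-1}u-i\p_t^{k-1}F$, and $\|P_{\leq N}w\|_X\lesssim N^2a_{k-1}$. Since $\sup_t\|w\|_X$ is finite, it follows that
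\[
\sup_t\|w\|_X\lesssim a_{k-1}+r_k.
\]
The function $V(u)$ is bounded in $L^1\cap L^\infty$, so $\|V(u)w\|_W\lesssim\|w\|_X$. Hence $\sup_t\|\p^\alpha F\|_W\lesssim a_{k-1}+r_k$. By \eqref{both} and Lemma \ref{weak}, $\sup_t\|w\|_Y$ obeys the same bound. This proves \eqref{top}.

\medskip\noindent\emph{Step 2. The logarithmic loss.}
Let $m_k=1+\max_{l\leq k+2}a_l$. We claim that
\begin{equation}\label{loss}
z_k\lesssim(k+1)m_k\qquad\text{for all }k\geq0.
\end{equation}

Let $|\alpha|=k$ and $g=P_N\p^\alpha u(t)$. We have $\|P_1f\|_Y\lesssim\|f\|_Y$, and $\|P_Nf\|_Y\lesssim N^{-2}\|\Delta f\|_Y$ for $N\geq2$. Since $\|g\|_\infty\lesssim N^{3/2}\|g\|_Y$, this gives
\[
\|g\|_Y+\|g\|_\infty\lesssim N^{-1/2}m_k.
\]
Next, the equation gives
\[
\p_t^ju=(i\Delta)^ju-i\sum_{l<j}(i\Delta)^{j-1-l}\p_t^lF.
\]
By Plancherel's theorem, $\|g\|_2\leq(2N)^{2k}(E+km_k)$. We apply Lemma \ref{lorentz}(2) with $L=C(k+1)(2N)^{2k+1}$ and obtain
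\[
\|g\|_Z\lesssim(k+1)m_kN^{-1/2}\log(2N).
\]
Summing over dyadic $N$ proves \eqref{loss}.

\medskip\noindent\emph{Step 3. The induction.}
We use shifted factorial weights of the kind that is classical in analytic regularity theory. Fix $K=K(E)\geq1$ such that $a_l\leq Kl!(l+1)^{-5}$ for $l\leq4$. We show that, for a suitable $\Lambda=\Lambda(E)\geq1$,
\begin{equation}\label{ind}
a_l\leq K\Lambda^{(l-4)_+}\frac{l!}{(l+1)^5}\qquad\text{for all }l\geq0.
\end{equation}
Let $k\geq5$, and assume \eqref{ind} for $l<k$. The implicit constants below may depend on $K$, but not on $\Lambda$ or $k$.

The sequence $l!(l+1)^{-5}$ is positive and eventually increasing. So \eqref{loss} gives
\begin{equation}\label{zind}
z_l\lesssim\Lambda^{(l-2)_+}\frac{l!}{(l+1)^2}\qquad\text{whenever }l+2<k.
\end{equation}
We expand $R_\alpha$ by the Leibniz rule. For a product of $p$ factors, the coefficients of the terms whose factors have orders $k_1,\dots,k_p$ add up to $k!/(k_1!\cdots k_p!)$. In each term we put a factor of highest order in $Y$ and the other factors in $Z$. Since $\|\cdot\|_\infty\leq\|\cdot\|_Z$, Lemma \ref{lorentz}(1) gives
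\begin{equation}\label{leib}
r_k\lesssim\sum_{p\in\{3,5\}}\ \sum_{\substack{k_1+\dots+k_p=k\\k>k_1\geq\dots\geq k_p\geq0}}\frac{k!}{k_1!\cdots k_p!}\,a_{k_1}z_{k_2}\cdots z_{k_p}.
\end{equation}
In this sum $k_1\geq k/5$ and $1\leq k_2\leq\lfloor k/2\rfloor\leq k-3$. Thus \eqref{ind} applies to $a_{k_1}$, and \eqref{zind} applies to all the other factors.

The resulting power of $\Lambda$ satisfies
\[
(k_1-4)_++\sum_{i\geq2}(k_i-2)_+\leq k-5.
\]
Indeed, if $k_1\geq4$, this follows from $(k_2-2)_+\leq k_2-1$. If $k_1\leq3$ and $k_2\leq2$, the left side is zero. If $k_1=k_2=3$, it is at most $1+(k-6)$.

Since $\sum_l(l+1)^{-2}<\infty$, it follows from \eqref{leib} that $r_k\lesssim\Lambda^{k-5}k!(k+1)^{-5}$. By \eqref{ind}, $a_{k-1}$ obeys the same bound. Now \eqref{top} gives
\[
a_k\leq C_1\Lambda^{k-5}\frac{k!}{(k+1)^5},
\]
where $C_1$ depends only on $E$. The choice $\Lambda=\max(1,C_1)$ closes the induction.

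Hence \eqref{zind} holds for all $l$, and this implies \eqref{analytic}. The Taylor series of $u$ at any real point converges for complex increments $\zeta$ with $\sum_j|\zeta_j|\leq1/(2\Lambda)$, with a uniform bound. This gives the holomorphic extension. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
In (1), cover the compact set by finitely many $L^2$ balls of radius $\e$ with centers in $W$. For a Schwartz function $\phi$, the dispersive estimate then gives
\[
\limsup_{|t|\to\infty}|\la u(t),e^{it\Delta}\phi\ra|\leq n\e\|\phi\|_2,
\]
where $n$ bounds the number of translates. Thus $u_+=u_-=0$, and Theorem \ref{t1} applies. In (2), the difference of the two solutions is real analytic on $\R^{1+3}$ and vanishes on a set of positive measure, so it is zero.
\end{proof}

\section{Proof of Theorem \ref{t2}}

\subsection{The limit solutions}

Let $u\in\Sol_E^+$. We first show that
\begin{equation}\label{tight}
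\lim_{N\to\infty}\limsup_{t\to\infty}\|P_{>N}\nabla u(t)\|_X=0.
\end{equation}
By \eqref{duh}, $\nabla u=e^{it\Delta}\nabla u_++\I_+\nabla F(u)$, and $|\nabla F(u)|\leq5V(u)|\nabla u|$. Given $\e>0$, \eqref{decay} shows that a sufficiently late time translate of $u$ satisfies \eqref{smallrad}. We apply Proposition \ref{gain} to this translate, using $\|\nabla u\|_X\leq E$, and we apply \eqref{decay} to the free wave. For $N\geq N_0$, the upper limit in \eqref{tight} is then at most $C\e$. This proves \eqref{tight}.

Now put $u_n(t,x)=u(t_n+t,x_n+x)$. On compact time intervals, $u_n$ is bounded in $L^\infty H^1$ and $\p_tu_n$ is bounded in $L^\infty H^{-1}$. So a subsequence converges to some $U$ in $L^5_{loc}(\R^3)$ and weakly in $H^1$, locally uniformly in $t\in\R$. The limit solves \eqref{nls}, and it inherits the bound $\|U(t)\|_{H^1}\leq E$ and the bound \eqref{str}. Hence $F(U)\in L^2_{loc}(\R;W^{1,6/5})$, and the Strichartz estimates give $U\in C(\R;H^1)$. Thus $U\in\Sol_E$.

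Let $\phi$ be a Schwartz function and $\phi_n=\phi(\cdot-x_n)$. By \eqref{duh} and by Duhamel's formula from time zero,
\begin{align*}
\la u_n(t),\phi\ra&=\la e^{i(t+t_n)\Delta}u_+,\phi_n\ra+i\int_0^\infty\la F(u_n(t+s)),e^{is\Delta}\phi\ra\,ds\\
&=\la e^{i(t+t_n)\Delta}u(0),\phi_n\ra-i\int_{-t-t_n}^0\la F(u_n(t+s)),e^{is\Delta}\phi\ra\,ds.
\end{align*}
The two free terms tend to zero by \eqref{decay}. The integrands converge for each $s$, and they are $O((1+|s|)^{-3/2})$ uniformly in $n$. By dominated convergence, $U=\I_+F(U)=\I_-F(U)$. So $U$ is nonradiative.

For fixed $N$, the functions $P_{\leq N}\nabla u_n$ converge to $P_{\leq N}\nabla U$ locally uniformly in $(t,x)$. We also have $\|f\|_{L^2(B_R)}\leq C_R\|f\|_X$. The high frequencies of $\nabla u_n$ are therefore controlled by \eqref{tight}, and those of $\nabla U$ by \eqref{smooth}. It follows that $u_n\to U$ in $C([-R,R];H^1(B_R))$. This proves (1).

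\subsection{The analytic approximation}

Let $U\in\Sol_E$ be nonradiative. If $N\geq2$ and $\hat f$ is supported in $N/2\leq|\xi|\leq2N$, then $\|f\|_\infty\leq C_0N^{-1}\max_j\|\p_{x_j}f\|_\infty$ with an absolute constant $C_0$. Applying this $k$ times and using \eqref{analytic}, we get $\|P_NU(0)\|_\infty\lesssim(C_0\Lambda k/N)^k$. We take $k$ to be the integer part of $N/(eC_0\Lambda)$. This gives
\[
\|P_NU(0)\|_\infty\leq C_2e^{-cN}\qquad\text{for all }N,
\]
where $c,C_2>0$ depend only on $E$.

For fixed $N$, choose $t_n\to\infty$ and $x_n$ such that $|P_Nu(t_n,x_n)|$ converges to $\limsup_{t\to\infty}\|P_Nu(t)\|_\infty$. Part (1) then gives
\begin{equation}\label{exp}
\limsup_{t\to\infty}\|P_Nu(t)\|_\infty\leq C_2e^{-cN}.
\end{equation}
Increase $C_2$ so that $\|P_1u(t)\|_\infty\leq C_2e^{-c}$ for all $t$. We can then choose dyadic numbers $N(t)\to\infty$, growing so slowly that
\[
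\|P_Nu(t)\|_\infty\leq2C_2e^{-cN}\qquad\text{for all }t\geq0,\ N\leq N(t).
\]
Set $a(t)=P_{\leq N(t)}u(t)$ and $r(t)=P_{>N(t)}u(t)$. Clearly $\|a(t)\|_{H^1}\leq E$. Each $P_Nu(t)$ is entire of exponential type at most $2N$, so
\[
|P_Nu(t,x+iy)|\leq e^{2N|y|}\|P_Nu(t)\|_\infty.
\]
Summing over $N\leq N(t)$, we see that $a(t)$ is bounded on $|\mathrm{Im}\,x|\leq c/4$ by a constant depending only on $E$.

For the remainder, $\|r(t)\|_2\leq E/N(t)\to0$. If $N(t)\geq4N$, then $r(t)=P_{>N(t)}P_{>N}u(t)$. So \eqref{tight} gives $\|\nabla r(t)\|_X\to0$, and hence $\sup_y\|r(t)\|_{H^1(B_1(y))}\to0$. Finally, the Sobolev inequality on unit balls gives
\[
\|r(t)\|_6^6\lesssim\|r(t)\|_{H^1}^2\sup_y\|r(t)\|_{H^1(B_1(y))}^4\to0.
\]
This proves (2).

\subsection{The radial case}

Let $\mu=0$, let $u$ be radial, and put $v(t)=u(t)-e^{it\Delta}u_+$. By Theorem 1.3 in \cite{tao04}, there is a function $u_b$ such that $\|\nabla(v-u_b)(t)\|_2\to0$ and, for large $t$,
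\[
|\nabla^ju_b(t,x)|\leq C(E)(1+|x|)^{-5/4-j},\qquad j=1,2.
\]
In particular, $\nabla u_b$ is bounded in $L^{3/2}$ and $\nabla^2u_b$ is bounded in $L^2$. The second bound gives
\begin{equation}\label{tight2}
\limsup_{t\to\infty}\|P_{>N}v(t)\|_{H^1}\lesssim N^{-1}.
\end{equation}

For fixed $N$, the function $P_N\nabla(u-u_b)(t)$ tends to zero in $L^\infty$, by \eqref{decay} and Bernstein's inequality. We apply the inequality $\|f\|_2\leq\|f\|_{3/2}^{3/4}\|f\|_\infty^{1/4}$ to $f=P_N\nabla u_b$ and use \eqref{exp}. For $N\geq2$ this gives
\[
\limsup_{t\to\infty}\|P_Nv(t)\|_2\lesssim N^{-1}(Ne^{-cN})^{1/4}\leq e^{-cN/4}.
\]
For $N=1$ we have $\|P_1v(t)\|_2\leq2E$. As before, we choose $N(t)\to\infty$ so slowly that $\|P_Nv(t)\|_2\lesssim e^{-cN/4}$ for all $N\leq N(t)$, and we set $b(t)=P_{\leq N(t)}v(t)$. Then $\|e^{\sigma|\nabla|}b(t)\|_2\lesssim1$ for $\sigma=c/16$. By \eqref{tight2}, $\|v(t)-b(t)\|_{H^1}\to0$. This proves (3). \qed

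\begin{thebibliography}{99}

\bibitem{bour} J. Bourgain, Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity. Int. Math. Res. Not. (1998), 253--283.

\bibitem{caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}. Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{chi} H. Chihara, Gain of analyticity for semilinear Schr\"odinger equations. arXiv:0708.2154.

\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$. Ann. of Math. 167 (2008), 767--865.

\bibitem{cf} R. C\^ote, X. Friederich, On smoothness and uniqueness of multi-solitons of the non-linear Schr\"odinger equations. arXiv:2006.10987.

\bibitem{ft} C. Foias, R. Temam, Gevrey class regularity for the solutions of the Navier--Stokes equations. J. Funct. Anal. 87 (1989), 359--369.

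\bibitem{fr} X. Friederich, Non dispersive solutions of the generalized KdV equations are typically multi-solitons. arXiv:2007.01577.

\bibitem{hr} J. K. Hale, G. Raugel, Regularity, determining modes and Galerkin methods. J. Math. Pures Appl. 82 (2003), 1075--1136.

\bibitem{hjw} A. Hassell, Q. Jia, X. Wu, Scattering in spacetime cones for the nonlinear Schr\"odinger equation. arXiv:2610.29265.

\bibitem{hs} N. Hayashi, S. Saitoh, Analyticity and global existence of small solutions to some nonlinear Schr\"odinger equations. Comm. Math. Phys. 129 (1990), 27--41.

\bibitem{hed} L. I. Hedberg, On certain convolution inequalities. Proc. Amer. Math. Soc. 36 (1972), 505--510.

\bibitem{kt} M. Keel, T. Tao, Endpoint Strichartz estimates. Amer. J. Math. 120 (1998), 955--980.

\bibitem{kopv} R. Killip, T. Oh, O. Pocovnicu, M. Visan, Solitons and scattering for the cubic-quintic nonlinear Schr\"odinger equation on $\R^3$. Arch. Ration. Mech. Anal. 225 (2017), 469--548.

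\bibitem{kv} R. Killip, M. Visan, Nonlinear Schr\"odinger equations at critical regularity. In: \emph{Evolution equations}, Clay Math. Proc. 17, Amer. Math. Soc., 2013, 325--437.

\bibitem{ll} Camille Laurent, C. Loyola, Global propagation of analyticity and unique continuation for semilinear conservative PDEs. arXiv:2602.11240. See also arXiv:2407.02866.

\bibitem{lm} C\'eline Laurent, Y. Martel, Smoothness and exponential decay of $L^2$-compact solutions of the generalized KdV equations. Comm. Partial Differential Equations 28 (2003), 2093--2107.

\bibitem{ot} M. Oliver, E. S. Titi, Analyticity of the attractor and the number of determining nodes for a weakly damped driven nonlinear Schr\"odinger equation. Indiana Univ. Math. J. 47 (1998), 49--73.

\bibitem{soffer} A. Soffer, Soliton dynamics and scattering. Proceedings of the International Congress of Mathematicians, Vol. III, Eur. Math. Soc., 2006, 459--471.

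\bibitem{tao04} T. Tao, On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation. Dyn. Partial Differ. Equ. 1 (2004). arXiv:math/0309428.

\bibitem{tao07} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations. Dyn. Partial Differ. Equ. 4 (2007). arXiv:math/0611402.

\bibitem{tvz} T. Tao, M. Visan, X. Zhang, The nonlinear Schr\"odinger equation with combined power-type nonlinearities. Comm. Partial Differential Equations 32 (2007), 1281--1343.

\bibitem{tes} A. Tesfahun, On the radius of spatial analyticity for cubic nonlinear Schr\"odinger equation. arXiv:1706.04659.

\end{thebibliography}

\end{document}
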